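\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\def \Z {\mathbb Z}
\def \R {\mathbb R}
\def \C {\mathbb C}
\def \T {\mathbb T}

\numberwithin{equation}{section}

\begin{document}

\title[A smooth Jewett--Krieger theorem]{A smooth Jewett--Krieger theorem and the local entropy theory of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every subshift embeds in a $C^\infty$ diffeomorphism of the closed manifold $S^{13}\times S^1$ which has no recurrent point outside the subshift.

Consequently every ergodic automorphism of finite entropy is isomorphic to a uniquely ergodic $C^\infty$ diffeomorphism. In particular a uniquely ergodic $C^\infty$ diffeomorphism can have positive entropy, which answers a question of Herman. A second construction gives such examples in every dimension at least four.

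We also determine all entropy functions of $C^\infty$ diffeomorphisms, and show that the local pressure and the entropy tuples of an arbitrary subshift are those of a diffeomorphism.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Local entropy theory grew out of Blanchard's entropy pairs \cite{Bl} and the local variational principle of Blanchard, Glasner and Host \cite{BGH}. It was extended to tuples and combinatorial independence in \cite{HY, KL}, to amenable groups in \cite{HYZ}, and to random dynamical systems by Dooley and Zhang \cite{DZ}. Surveys are given in \cite{GY, GL}. For a homeomorphism $T$ of a compact metric space $X$, a finite open cover $\mathcal U$ and a continuous function $\varphi$, its central formula reads (\cite{HYi}, \cite[(1.2)]{DZ})
\begin{equation} \label{lvp}
P(T,\varphi,\mathcal U)=\max_{\mu\in\mathcal P(X,T)}\Big[h_\mu(T,\mathcal U)+\int\varphi\,d\mu\Big],
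\end{equation}
where $\mathcal P(X,T)$ is the set of invariant Borel probability measures.

One of the main conclusions of the theory is that positive entropy always produces a weak substitute for a horseshoe: there are two disjoint closed sets which are visited in all possible patterns along a set of times of positive density (see \cite{HL} for random systems). For general homeomorphisms a true horseshoe cannot be expected. Hahn and Katznelson \cite{HK} found uniquely ergodic subshifts of positive entropy, and by the theorem of Jewett and Krieger \cite{Je, Kr} every ergodic automorphism has a uniquely ergodic model.

\medskip

The examples for which the theory is set up in \cite[\S 4]{DZ} are of two kinds, symbolic and smooth. It has long been asked whether the smooth ones obey stronger laws. On surfaces they do, since Katok \cite{Ka} proved that a $C^2$ surface diffeomorphism of positive entropy contains horseshoes. In higher dimensions Katok conjectured that every number in $[0,h_{\rm top}(f))$ is still the entropy of an ergodic measure (see \cite{Su, QS}). Herman \cite{He2} raised the most basic form of the problem: can a smooth diffeomorphism of a closed manifold have positive entropy and only one invariant measure?

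The closest earlier results that we know are the following. Herman \cite{He1} constructed a minimal analytic diffeomorphism of positive entropy, but it has many invariant measures. Building on work of Rees \cite{Re}, B\'eguin, Crovisier and Le Roux \cite{BCL} constructed minimal uniquely ergodic \emph{homeomorphisms} of manifolds with positive entropy. Lind and Thouvenot \cite{LT} represented every ergodic automorphism of finite entropy by one of the many invariant measures of a toral automorphism. In the other direction, intermediate entropies have been obtained under hyperbolicity or tracing hypotheses, for example in \cite{Su, QS, ZR}.

\medskip

\emph{The purpose of this paper is to show that, in high dimensions, smoothness imposes no law on invariant measures or on local entropy which does not already hold for all subshifts.} Our main result, Theorem \ref{main}, states that for every subshift $(Y,\sigma)$ there are a $C^\infty$ diffeomorphism $f$ of $M=S^{13}\times S^1$ and an equivariant embedding $j:Y\to M$ such that every recurrent point of $f$ lies in $j(Y)$. Hence
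\begin{equation} \label{meas}
\mathcal P(M,f)=j_*\mathcal P(Y,\sigma).
\end{equation}
This has the following consequences.
\begin{enumerate}
\item An ergodic automorphism is isomorphic to a uniquely ergodic $C^\infty$ diffeomorphism of a closed manifold if and only if it has finite entropy (Theorem \ref{jk}). In particular Herman's question has an affirmative answer.
\item The entropy functions of $C^\infty$ diffeomorphisms are exactly the non-negative affine upper semi-continuous real functions on metrizable Choquet simplices (Theorem \ref{entfun}).
\item The two systems have the same local pressure \eqref{lvp} and the same entropy tuples (Theorem \ref{local}).
\end{enumerate}
By a different argument we answer Herman's question in every dimension at least four (Theorem \ref{four}). For flows, four is the least possible dimension. None of our examples is minimal.

\medskip

It is easy to embed $Y$ in a smooth system and to push the other orbits up the gradient of a function. This elementary device already contradicts Katok's conjecture, and we claim no priority for that observation. It does not give \eqref{meas}, because invariant measures survive at the maximum and at the minimum of the function. The difficulty lies in removing these last measures. We drain the maximum into $Y$ through a thin tube of periodic sinks, and we feed the minimum from $Y$ through a thin tube of periodic sources. The periods tend to infinity along the tubes, and the periodic orbits follow $Y$ for most of their period, although $Y$ is of saddle type.

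Several ingredients are borrowed. Expansion is cancelled by exchanging the stable and unstable directions, as in the work of Ma\~n\'e and Bochi \cite{Bo}. The sinks are stabilized by comparing the present state with an earlier one, as in the delayed feedback of Pyragas \cite{Py}. Attraction through longer and longer visits goes back to an example of Bowen (see \cite{Ta}). The four-dimensional example uses a mirror symmetry like that of Wilson's plug \cite{Wi}, and the classical mechanism for periodic orbits of reversible flows \cite{De}.

\medskip

There are three parts. Part \ref{p1} contains two elementary lemmas and an explicit smooth flow which carries a given subshift. In Part \ref{p2}, we state the main theorem in \S \ref{s-main} and reduce it to two propositions, which are proved in \S \ref{s-sinks} and \S \ref{s-close}. The four-dimensional example occupies \S \ref{s-four}. Part \ref{p3} treats invariant measures in \S \ref{s-meas} and local entropy in \S \ref{s-local}.

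\part{Preliminaries} \label{p1}

We write $\T=\R/\Z$. A \emph{subshift} is a non-empty closed subset $Y$ of $\{0,\dots,k-1\}^\Z$ with $\sigma Y=Y$, where $(\sigma y)_n=y_{n+1}$.

\medskip

{\noindent\bf Standard Assumption 1. \it Smooth means $C^\infty$, and a closed manifold is compact, connected and without boundary.}

\section{Recurrence and flat drifts}

This section records the two facts by which we remove invariant measures.

The flow of a vector field $Z$ is denoted by $Z^t$. A point $p$ is \emph{recurrent} if $Z^{t_n}p\to p$ for some sequence $t_n\to+\infty$. Recurrence for a homeomorphism is defined in the same way. The set of recurrent points is invariant. By Poincar\'e's theorem it has full measure for every invariant probability measure.

\begin{lem} \label{mono}
Let $F$ be a continuous real function on an open set containing $\{Z^tp:t\ge t_0\}$. If $t\mapsto F(Z^tp)$ is monotone and non-constant on $[t_0,\infty)$, then $p$ is not recurrent. The same holds for homeomorphisms.
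\end{lem}
\begin{proof}
Put $q=Z^{t_0}p$. The values $F(Z^tq)$ stay away from $F(q)$ for large $t$. So $q$ is not recurrent, and neither is $p$.
\end{proof}

\begin{lem} \label{flat}
Let $U$ be an open subset of a closed manifold $M$, and $W$ a smooth vector field on $U$. There is a smooth function $\rho\ge0$ on $M$ with $\{\rho>0\}=U$ such that $\rho W$, extended by zero, is smooth on $M$.
\end{lem}
\begin{proof}
Take a partition of unity $(\rho_i)$ on $U$ with compact supports. Put $\rho=\sum\epsilon_i\rho_i$, where $\epsilon_i>0$ is so small that $\epsilon_i\rho_i$ and $\epsilon_i\rho_iW$ have $C^i$ norm at most $2^{-i}$.
\end{proof}

\section{A smooth flow carrying a subshift} \label{s-flow}

In this section we embed the suspension of a subshift in a flow on $\R^4$ whose derivative is known explicitly.

\medskip

{\noindent\bf Standard Assumption 2. \it Until the end of \S \ref{s-close}, $Y\subseteq\{0,\dots,k-1\}^\Z$ is a fixed subshift.}

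\medskip

Write the points of $\R^4=\R^2\times\C$ as $(u,s,z)$, and let
$$J(u,s,z)=(s,-u,z).$$
This linear map has determinant $1$.

\begin{prop} \label{psi}
There are $\ell>0$, a complete smooth flow $\psi_t$ on $\R^4$ and a topological embedding $j:Y\to\{z=1\}$ with the following properties.
\begin{enumerate}
\item $\psi_\ell\circ j=j\circ\sigma$, and $\psi_t$ multiplies $z$ by $e^{2\pi it/\ell}$. Thus $\hat Y=\bigcup_{0\le t\le\ell}\psi_t(j(Y))$ is compact and invariant, and $\hat Y\cap\{z=1\}=j(Y)$.
\item For all $x\in\hat Y$ and $t\in\R$, every eigenvalue of $J\,D\psi_t(x)$ has modulus $1$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $\delta\in(0,1)$ and then $\ell>2$ so that
$$k(1-e^{-2\delta})+2ke^{2\delta}\sum_{m\ge1}e^{-m\ell}<\tfrac14 .$$
Let $\beta\ge0$ be smooth, supported in $[-\delta,\delta]$, with integral $1$. For $y\in Y$ put
\begin{gather*}
\pi_y(t)=\sum_{n\in\Z}y_n\beta(t-n\ell),\\
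u_y(t)=\int_t^\infty e^{t-r}\pi_y(r)\,dr,\qquad s_y(t)=\int_{-\infty}^te^{r-t}\pi_y(r)\,dr .
\end{gather*}
Then $u_y'=u_y-\pi_y$ and $s_y'=-s_y+\pi_y$. Moreover $u_y(t)+s_y(t)=\int e^{-|t-r|}\pi_y(r)\,dr$, so the choice of $\delta$ and $\ell$ gives
\begin{equation} \label{read}
|u_y(t)+s_y(t)-y_n|<\tfrac14\quad\text{whenever }|t-n\ell|\le\delta .
\end{equation}
Take a bounded smooth $\chi:\R\to\R$ which equals $m$ on $[m-\frac13,m+\frac13]$ for $m=0,\dots,k-1$. Take a bounded smooth $B:\C\to\R$ with $B(e^{2\pi it/\ell})=\sum_n\beta(t-n\ell)$. Let $\psi_t$ be the flow of
\begin{equation} \label{ode}
\dot u=u-B(z)\chi(u+s),\qquad\dot s=-s+B(z)\chi(u+s),\qquad\dot z=\frac{2\pi i}{\ell}z .
\end{equation}
It is complete, because the field is a bounded perturbation of a linear one.

By \eqref{read}, the curve $c_y(t)=(u_y(t),s_y(t),e^{2\pi it/\ell})$ solves \eqref{ode}. Set $j(y)=c_y(0)$. This map is continuous. It is injective because, by \eqref{read}, the orbit of $j(y)$ determines every $y_n$. Since $c_{\sigma y}(t)=c_y(t+\ell)$, we have (1).

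At each point of $c_y$, either $B(z)=0$ or $\chi'(u+s)=0$. So the derivatives of $B(z)\chi(u+s)$ with respect to $u$ and $s$ vanish along $\hat Y$. For $x\in\hat Y$ the variational equation therefore gives
$$D\psi_t(x)=\begin{pmatrix}e^t&0&*\\0&e^{-t}&*\\0&0&R_t\end{pmatrix},\qquad
J\,D\psi_t(x)=\begin{pmatrix}0&e^{-t}&*\\-e^t&0&*\\0&0&R_t\end{pmatrix},$$
where $R_t$ is a rotation of $\C$. The eigenvalues of the second matrix are $\pm i$ and those of $R_t$. This proves (2).
\end{proof}

\part{A Realization Theorem for Subshifts} \label{p2}

\section{The realization theorem} \label{s-main}

We now state the main theorem and deduce it from two propositions, whose proofs are given in the next two sections.

\begin{thm} \label{main}
For every subshift $Y$ there are a smooth diffeomorphism $f$ of $M=S^{13}\times\T$, isotopic to the identity, and a topological embedding $j:Y\to M$ such that $f\circ j=j\circ\sigma$ and every recurrent point of $f$ belongs to $j(Y)$.
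\end{thm}

\begin{rem}
The invariant measures of $f$ will have some zero Lyapunov exponents. So there is no conflict with Katok's results \cite{Ka} on hyperbolic measures.
\end{rem}

The two propositions are linked by the following notion.

\begin{defn} \label{adm}
A smooth family of vector fields
$$X_b=\kappa(b,\theta)\,\partial_\theta+V_{b,\theta}(\xi),\qquad(\xi,\theta)\in\R^d\times\T,\quad|b|\le1,$$
with $V_{b,\theta}$ a vector field on $\R^d$, is called \emph{admissible} if $\kappa>0$ for $b\ne0$ and it is given together with a bounded smooth map $(b,\theta)\mapsto\gamma_b(\theta)\in\R^d$, defined for $0<|b|\le1$, such that:
\begin{enumerate}
\item the graph of $\gamma_b$ is a periodic orbit of $X_b$;
\item all multipliers of this orbit have modulus less than $1$ if $b>0$, and greater than $1$ if $b<0$.
\end{enumerate}
The \emph{limit set} $L$ consists of all limits of sequences $(\gamma_{b_n}(\theta_n),\theta_n)$ with $b_n\to0$.
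\end{defn}

Here the multipliers are the eigenvalues of the derivative of the return map to a section $\theta=\text{const}$. The set $L$ is compact. It is invariant under $X_0$, by continuous dependence of solutions on $b$.

\begin{prop} \label{family}
There is an admissible family with $d=12$ such that, on the set
$$K_0=\hat Y\times\{0\}\times\{0\}\times\{0\}\subseteq\R^4\times\R^4\times\R^4\times\T,$$
the field $X_0$ generates the flow $\psi_t$, and no point of $L\setminus K_0$ is recurrent for $X_0$.
\end{prop}

\begin{prop} \label{closing}
Let $(X_b)$ be an admissible family, and let $K\supseteq L$ be a compact $X_0$-invariant set. There are a smooth embedding of $\R^d\times\T$ in $S^{d+1}\times\T$ and a smooth vector field $Z$ on $S^{d+1}\times\T$ such that $Z=X_0$ on $K$ and every recurrent point of $Z$ lies in $K$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{closing} to the family of Proposition \ref{family}, with $K=K_0\cup L$. We obtain a vector field $Z$ on $M$ whose recurrent points all lie in $K_0$. We identify $K_0$ with $\hat Y$, so that $Z^t=\psi_t$ there.

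Let $\tau:M\to[0,1]$ be a smooth function which equals $(1-\operatorname{Re}z)/2$ on $\hat Y$, and define
$$f(p)=Z^{\ell+\epsilon\tau(p)}(p).$$
For small $\epsilon>0$ this map is $C^1$ close to $Z^\ell$. Hence it is a diffeomorphism isotopic to the identity. It equals $\psi_\ell$ on $j(Y)$, so $f\circ j=j\circ\sigma$.

A recurrent point of $f$ is recurrent for $Z$, and so it lies in $\hat Y$. On $\hat Y$ write $z=e^{2\pi i\alpha}$. Then $f$ acts on $\alpha\in\T$ by
$$\alpha\mapsto\alpha+\frac\epsilon\ell\sin^2\pi\alpha .$$
For small $\epsilon$ this map sends $(0,1)$ into itself and strictly increases each point of it. By Lemma \ref{mono}, a recurrent point has $z=1$, that is, it lies in $j(Y)$.
\end{proof}

\section{Sinks and sources which follow the subshift} \label{s-sinks}

In this section we prove Proposition \ref{family}. We first find fixed points for maps of the form ``flow for time $T$, then apply a diffeomorphism'', where the diffeomorphism does not depend on $T$.

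Write the points of $\R^{12}$ as $(x,v,w)$ with $x,v,w\in\R^4$, and consider the flow
$$\Phi_t(x,v,w)=(\psi_tx,\ e^tv,\ e^{-t}w).$$
The coordinates $v$ and $w$ serve as a memory which is close to zero during most of a long orbit segment. Fix $x_0\in\hat Y$ and put $x_t=\psi_tx_0$. Fix $a\in\R^4$ with $|a|>\max_{x\in\hat Y}|x|$. Define affine maps $g_+$ and $g_-$ by
\begin{align*}
g_+(x,v,w)&=\big(x_0+\tfrac13J(x+a-v),\ w,\ x+a\big),\\
g_-^{-1}(x,v,w)&=\big(x_0+\tfrac13J(x-a-w),\ x-a,\ v\big).
\end{align*}
The linear part of each right-hand side has the form $\operatorname{diag}(\frac13J,I,I)\cdot(m\otimes I_4)$ for an invertible $3\times3$ matrix $m$. Its determinant is $3^{-4}(\det m)^4>0$. So $g_\pm$ are invertible and preserve orientation. For $T\ge0$ put
$$p^+_T=\big(x_0,\ e^{-T}(x_T+a),\ x_T+a\big),\qquad p^-_T=\big(x_{-T},\ e^{-T}(x_{-T}-a),\ x_{-T}-a\big).$$
Then
\begin{equation} \label{seg}
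\begin{aligned}
\Phi_tp^+_T&=\big(x_t,\ e^{t-T}(x_T+a),\ e^{-t}(x_T+a)\big),\\
\Phi_tp^-_T&=\big(x_{t-T},\ e^{t-T}(x_{-T}-a),\ e^{-t}(x_{-T}-a)\big).
\end{aligned}
\end{equation}

\begin{lem} \label{sink}
For every $T\ge0$, the point $p^\pm_T$ is fixed by $g_\pm\circ\Phi_T$. The eigenvalues of the derivative at this point have modulus less than $1$ for the sign $+$, and greater than $1$ for the sign $-$.
\end{lem}
\begin{proof}
The identities $g_+(\Phi_Tp_T^+)=p_T^+$ and $g_-^{-1}(p_T^-)=\Phi_Tp_T^-$ follow from \eqref{seg}.

Put $D=D\psi_T(x_0)$. The derivative of $g_+\circ\Phi_T$ at $p_T^+$ is the invertible map
\begin{equation} \label{der}
(\zeta_1,\zeta_2,\zeta_3)\mapsto\big(\tfrac13J(D\zeta_1-e^T\zeta_2),\ e^{-T}\zeta_3,\ D\zeta_1\big).
\end{equation}
Let $(\zeta_1,\zeta_2,\zeta_3)$ be a complex eigenvector with eigenvalue $\lambda\ne0$. Then $\zeta_3=\lambda^{-1}D\zeta_1$ and $e^T\zeta_2=\lambda^{-2}D\zeta_1$. Hence $\zeta_1\ne0$ and
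$$\lambda\zeta_1=\tfrac13(1-\lambda^{-2})\,JD\zeta_1 .$$
So $\zeta_1$ is an eigenvector of $JD$, and Proposition \ref{psi}(2) gives $|\lambda|=\frac13|1-\lambda^{-2}|$. If $|\lambda|\ge1$, the right-hand side would be at most $\frac23$. Therefore $|\lambda|<1$.

The inverse of $g_-\circ\Phi_T$ is conjugate by $\Phi_T$ to $g_-^{-1}\circ\Phi_{-T}$. The derivative of the latter map at $\Phi_Tp_T^-$ is \eqref{der} with $D=D\psi_{-T}(x_0)$ and with the last two coordinates interchanged. So the same computation applies.
\end{proof}

\begin{lem} \label{glue}
There is a diffeomorphism $g$ of $\R^{12}$, smoothly isotopic to the identity through diffeomorphisms, which equals $g_+$ near each point $\Phi_Tp_T^+$ and $g_-$ near each point $\Phi_Tp_T^-$, $T\ge0$.
\end{lem}
\begin{proof}
Consider the two open convex sets
$$O_\pm=\{\pm\langle v,a\rangle>0\}\cap g_\pm^{-1}\big(\{\pm\langle w,a\rangle>0\}\big).$$
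They are disjoint, and so are $g_+(O_+)$ and $g_-(O_-)$. By \eqref{seg} and the choice of $a$, the set $\{\Phi_Tp_T^\pm:T\ge0\}$ has compact closure in $O_\pm$. Since $O_\pm$ is diffeomorphic to $\R^{12}$, this closure lies in the interior of a smoothly embedded closed disc $D_\pm\subseteq O_\pm$.

We use the disc theorem for two discs \cite[Chapter 8, Theorem 3.2]{Hi2}: in a connected oriented manifold of dimension at least two, any two orientation-preserving embeddings of a disjoint union of two closed discs of full dimension differ by a diffeomorphism isotopic to the identity. Applied to the inclusion of $D_+\cup D_-$ and to the map given by $g_\pm$ on $D_\pm$, it yields $g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{family}]
Parametrize $\T$ by $[-\frac14,\frac34]$. Let $G_\theta$, $\theta\in[\frac14,\frac34]$, be an isotopy which is the identity for $\theta$ near $\frac14$ and equals $g$ for $\theta$ near $\frac34$. Let $W_\theta$ be the time-dependent vector field which generates it, and put $W_\theta=0$ for $|\theta|\le\frac14$. Let $\alpha:\T\to[0,1]$ be smooth, supported in $(-\frac14,\frac14)$ and equal to $1$ near $0$. Denote by $\Xi$ the generator of $\Phi_t$, and set
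$$X_b=(b^2+\sin^2\pi\theta)(\partial_\theta+W_\theta)+\alpha(\theta)\,\Xi .$$
On $\{\theta=0\}$ we have $X_0=\Xi$, so $X_0$ generates $\psi_t$ on $K_0$.

For $b\ne0$ put
$$t_b(\theta)=\int_{-1/4}^\theta\frac{\alpha(r)\,dr}{b^2+\sin^2\pi r},\qquad T(b)=t_b(\tfrac14).$$
Using $\theta$ as time, we see that the return map of $X_b$ to $\{\theta=-\frac14\}$ is $g\circ\Phi_{T(b)}$. Let $\pm$ be the sign of $b$, and define
$$\gamma_b(\theta)=\begin{cases}\Phi_{t_b(\theta)}\,p^\pm_{T(b)},&-\frac14\le\theta\le\frac14,\\[2pt] G_\theta\,\Phi_{T(b)}\,p^\pm_{T(b)},&\frac14\le\theta\le\frac34.\end{cases}$$
By Lemmas \ref{sink} and \ref{glue}, the graph of $\gamma_b$ is a periodic orbit with the multipliers required in Definition \ref{adm}. It depends smoothly on $b\ne0$. The points \eqref{seg} are bounded for $0\le t\le T$, so the $\gamma_b$ are uniformly bounded. Thus the family is admissible.

Suppose that $b_n\to0$ and $\theta_n\to0$. The integral of $\alpha(r)/\sin^2\pi r$ diverges on each side of $0$. Hence both $t_{b_n}(\theta_n)$ and $T(b_n)-t_{b_n}(\theta_n)$ tend to infinity. By \eqref{seg}, the $v$ and $w$ coordinates of $\gamma_{b_n}(\theta_n)$ tend to $0$, while its $x$ coordinate lies in $\hat Y$. This proves that $L\cap\{\theta=0\}\subseteq K_0$.

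So a point of $L\setminus K_0$ has $\theta\ne0$. Along its $X_0$-orbit we have $\dot\theta=\sin^2\pi\theta$. Therefore $\theta$, taken in $(0,1)$, stays in this interval and is strictly increasing. By Lemma \ref{mono} the point is not recurrent.
\end{proof}

\section{Closing up the manifold} \label{s-close}

In this section we prove Proposition \ref{closing}. The parameter $b$ becomes the height on a sphere. We then add a drift in $b$, which points downwards inside two tubes around the periodic orbits and upwards elsewhere.

We identify $\R^d\cup\{\infty\}$ with the unit sphere $S^d\subseteq\R^{d+1}$ by
$$P(\xi)=\frac{(1-|\xi|^2,\ 2\xi)}{1+|\xi|^2},$$
and write $P_1$ for the first coordinate of $P$. Vector fields of the form $\xi\mapsto c\xi+\xi_0$ with $c\in\R$ generate M\"obius maps. So they extend smoothly to $S^d$, jointly in $c$ and $\xi_0$. Direct differentiation shows that
\begin{equation} \label{stereo}
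\dot\xi=-\xi\quad\text{corresponds to}\quad\dot P=e_1-P_1P .
\end{equation}
The manifold $M=S^{d+1}\times\T$ is obtained from
$$M^\circ=S^d\times\T\times(-3,3)\ni(\xi,\theta,b)$$
by adding two circles $C^+$ and $C^-$. Near $C^\pm$ we use the coordinates $(\eta,\theta)$, where $\eta=(3\mp b)P(\xi)\in\R^{d+1}$ and $C^\pm=\{\eta=0\}$. We regard $\R^d\times\T$, and hence $K$, as a subset of the level $\{b=0\}$.

\begin{proof}[Proof of Proposition \ref{closing}]
{\bf Step One: extending the family.} Cut off $V_{b,\theta}$ outside a large ball whose interior contains the projection of $K$ and the images of all $\gamma_b$. The family is then defined on $S^d\times\T$. After a change of the parameter which is the identity near $0$ and preserves its sign, we may assume that the family is independent of $b$ near $b=1$ and near $b=-1$.

We join $X_1$ to a standard field by three smooth paths. Along each of them there is a smoothly varying periodic graph whose multipliers have modulus less than $1$. Write $\gamma=\gamma_1$.
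\begin{enumerate}
\item Divide $X_1$ by $1-t+t\kappa(1,\theta)$, with $t$ going from $0$ to $1$. This does not change the orbits. It ends at a field $\partial_\theta+V_\theta(\xi)$ with $V_\theta$ compactly supported.
\item Fix $c_0>\max_\theta\|DV_\theta(\gamma(\theta))\|$, and take
$$\partial_\theta+V_\theta(\xi)-c\,(\xi-\gamma(\theta))$$
with $c$ going from $0$ to $c_0$. The graph of $\gamma$ remains an orbit, and its multipliers are multiplied by $e^{-c}$.
\item With $t$ going from $1$ to $0$, take
$$\partial_\theta+t\,V_\theta\big(\xi+(1-t)\gamma(\theta)\big)-c_0\,(\xi-t\gamma(\theta)).$$
The graph of $t\gamma$ is an orbit. The linearization along it is $t\,DV_\theta(\gamma(\theta))-c_0I$, which contracts the Euclidean norm. The path ends at $\partial_\theta-c_0\xi$.
\end{enumerate}
Run through these paths as $b$ goes from $1$ to $2$, making each of them stationary near its ends. For $2\le b<3$ put $X_b=\partial_\theta-c(b)\xi$ and $\gamma_b=0$. Here $c$ is smooth and positive, equal to $c_0$ near $2$ and to $1/(3-b)$ near $3$.

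For negative $b$, apply the same procedure after reversing both time and $\theta$. We obtain a smooth family $X_b$, $|b|<3$, with attracting graphs $\gamma_b$ for $b>0$ and repelling graphs $\gamma_b$ for $b<0$, such that
\begin{equation} \label{ends}
X_b=\partial_\theta\mp\frac{\xi}{3\mp b}\quad\text{for $b$ near }\pm3 .
\end{equation}

\medskip

{\noindent\bf Step Two: the tubes.} Let $0<b<3$, and use $\theta$ as time. For $\zeta\in\R^d$ let $\zeta(r)$ be the solution of the equation linearized along $\gamma_b$ with $\zeta(\theta)=\zeta$, and put
$$Q_{b,\theta}(\zeta)=\int_\theta^\infty|\zeta(r)|^2\,dr,\qquad q(\xi,\theta,b)=Q_{b,\theta}(\xi-\gamma_b(\theta)).$$
The integrand and its derivatives decay exponentially, locally uniformly in $b$. So $Q_{b,\theta}$ is a positive definite quadratic form, smooth in $(b,\theta)$ and periodic in $\theta$. Also
$$X_bq=\kappa\cdot\big(-|\xi-\gamma_b(\theta)|^2+O(|\xi-\gamma_b(\theta)|^3)\big),$$
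locally uniformly in $b$, where $\kappa>0$ is the $\theta$-component of $X_b$. Hence there is a smooth function $\epsilon(b)>0$ such that
\begin{equation} \label{inward}
X_bq<0\quad\text{on }\{q=\epsilon(b)\},
\end{equation}
and such that $q\le\epsilon(b)$ implies $|\xi-\gamma_b(\theta)|\le b$ when $b\le1$. For $b\ge2$ we have $q=|\xi|^2/(2c(b))$, and \eqref{inward} holds for every positive value of $\epsilon(b)$. So we may also arrange that $\{q<\epsilon(b)\}=\{|\xi|<1\}$ for $b$ near $3$. Define
$$U^+=\{0<b<3,\ q<\epsilon(b)\},\qquad\Sigma^+=\{0<b<3,\ q=\epsilon(b)\}\cup C^+ .$$
Near $C^+$ these sets are $\{\eta_1>0\}$ and $\{\eta_1=0\}$. As $b\to0$ the tube shrinks to the graphs $\gamma_b$, and $L\subseteq K$. Therefore the boundary of $U^+$ in $M$ satisfies
\begin{equation} \label{bd}
\Sigma^+\subseteq\partial U^+\subseteq\Sigma^+\cup K .
\end{equation}
Define $U^-$ and $\Sigma^-$ in $\{b<0\}$ in the same way, with time reversed. Finally let
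$$U^0=M\setminus(U^+\cup U^-\cup\Sigma^+\cup\Sigma^-\cup K).$$
This set is open, by \eqref{bd} and its analogue for $U^-$.

\medskip

{\noindent\bf Step Three: the drift.} By Lemma \ref{flat}, there is a smooth function $\rho$ on $M^\circ$ which is positive on $U^0$, negative on $U^+\cup U^-$, and zero elsewhere. For $|b|$ near $3$ the function $-P_1(\xi)$ has the same signs. Interpolating by means of a cut-off function of $b$, we may assume that $\rho=-P_1(\xi)$ for $|b|$ close to $3$. Put
$$Z=X_b+\rho\,\partial_b\quad\text{on }M^\circ .$$
Near $C^\pm$ write $r=3\mp b$. By \eqref{stereo} and \eqref{ends},
$$\dot r=\pm P_1,\qquad\dot P=\pm(e_1-P_1P)/r,$$
so that $\dot\eta=\pm e_1$. Thus $Z=\partial_\theta\pm\partial_{\eta_1}$ near $C^\pm$, and $Z$ extends smoothly to $M$. On $K$ we have $\rho=0$, so $Z=X_0$ there. In particular $K$ and $M\setminus K$ are invariant under $Z$.

\medskip

{\noindent\bf Step Four: recurrence.} On $\Sigma^+\setminus C^+$ we have $\rho=0$, and so $Z(q-\epsilon(b))=X_bq<0$. On $C^+$ we have $Z\eta_1=1$. Thus $Z$ crosses $\Sigma^+$ transversally, and always into $U^+$.

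Let $p\notin K$. By \eqref{bd}, once the orbit of $p$ has entered $U^+$ it cannot leave. So it meets $\Sigma^+$ at most once. Reversing time, we see that it meets $\Sigma^-$ at most once. Hence from some time on it stays in $U^+\cup U^-\cup U^0$, where $\dot b=\rho\ne0$. From that time on $b$ is strictly monotone along the orbit. By Lemma \ref{mono}, $p$ is not recurrent.
\end{proof}

The proof of Theorem \ref{main} is now complete.

\section{An example in dimension four} \label{s-four}

If we ask only for positive entropy, and not for a prescribed subshift, the dimension can be much smaller. This section does not use \S\S \ref{s-flow}--\ref{s-close}.

\begin{thm} \label{four}
There is a smooth uniquely ergodic flow of positive entropy on a closed $4$-manifold. For every $n\ge4$ there is a smooth uniquely ergodic diffeomorphism of positive entropy on a closed $n$-manifold.
\end{thm}

\begin{rem}
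A uniquely ergodic flow of positive entropy has neither fixed points nor closed orbits. A smooth flow without fixed points on a closed $3$-manifold has closed orbits if its entropy is positive (\cite{Ka}, \cite{LS}). So for flows the dimension in Theorem \ref{four} is optimal.
\end{rem}

We need a symmetric version of the constructions in \cite{HK, Gr}.

\begin{lem} \label{sym}
There is a subshift $Y\subseteq\{-1,1\}^\Z$ of positive entropy which is invariant under $(y_n)\mapsto(-y_{-n})$ and on which $\sigma^2$ is uniquely ergodic.
\end{lem}
\begin{proof}
Let $\mathcal W_0$ consist of the two words of length $L_0=1$. Suppose that $\mathcal W_n$ consists of $N_n$ words of odd length $L_n$. Given $m_n>n$, put $r_n=2m_nN_n+1$. Let $\mathcal W_{n+1}$ be the set of concatenations $w_1\cdots w_{r_n}$ of words from $\mathcal W_n$ in which each word of $\mathcal W_n$ occurs at least $m_n$ times with an even index and at least $m_n$ times with an odd index. Since $r_n$ is odd, induction shows that each $\mathcal W_n$ is closed under reversing a word and changing its signs.

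By Stirling's formula, $L_{n+1}^{-1}\log N_{n+1}\to L_n^{-1}\log N_n$ as $m_n\to\infty$. So we can choose the $m_n$ with $L_n^{-1}\log N_n>\frac12\log2$ for all $n$. Let $Y$ be the set of sequences which, for every $n$, can be cut into words from $\mathcal W_n$. It has the required symmetry. Every word of $\mathcal W_n$ occurs in $Y$, so the entropy is at least $\frac12\log2$.

Fix a word $w$, and let $c_n$ be the total number of its occurrences in the words of $\mathcal W_n$. Recall that $L_n$ is odd. So in any word of $\mathcal W_{n+1}$, the number of occurrences of $w$ at positions of a prescribed parity is $m_nc_n+O(|w|r_n+L_n)$. After division by $L_{n+1}=r_nL_n$, the error tends to zero. Hence all $\sigma^2$-invariant measures on $Y$ give the same mass to the cylinder of $w$ at any given position.
\end{proof}

\begin{lem} \label{geod}
Let $N$ be the unit tangent bundle of a closed hyperbolic surface of genus two, and let $\iota:N\to N$ send each vector to its opposite. The geodesic flow has a compact invariant set $\Lambda=\iota\Lambda$ on which it is uniquely ergodic with positive entropy.
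\end{lem}
\begin{proof}
Take an embedded pair of pants with geodesic boundary. Cut it into a disc along two disjoint geodesic arcs orthogonal to the boundary, labelled $\mathsf a$ and $\mathsf b$. Record the successive crossings of the arcs, with signs. This identifies the return map to the arcs, for the geodesics which stay in the pair of pants, with the shift on bi-infinite reduced words in $\mathsf a^{\pm1},\mathsf b^{\pm1}$ (see \cite{Se}). Reversing a geodesic reverses its word and inverts the letters.

Let $\Lambda$ correspond to the words $\cdots\mathsf a^{y_0}\mathsf b^{y_1}\mathsf a^{y_2}\mathsf b^{y_3}\cdots$, with $y$ in the subshift $Y$ of Lemma \ref{sym}. Then $\iota\Lambda=\Lambda$. The flow on $\Lambda$ is a suspension of $(Y,\sigma^2)$ with a continuous positive roof. So it is uniquely ergodic and has positive entropy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
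Let $A$ be the geodesic vector field on $N$, so that $\iota_*A=-A$. Let $M$ be obtained from $N\times[-1,1]$ by gluing $(x,1)$ to $(\iota x,-1)$, and let $\Sigma\cong N$ be the resulting seam. The formula $R(x,\theta)=(\iota x,-\theta)$ defines a smooth involution of $M$. Since $\iota$ has no fixed point, the fixed set of $R$ is exactly $\Sigma$.

Take an even smooth function $\alpha(\theta)$ which is $1$ near $0$ and $0$ near $\pm1$. Take a smooth function $\phi=\phi\circ R\ge0$ which is $1$ near $\Sigma$ and vanishes exactly on $\Lambda\times\{0\}$. Put
$$X=\alpha(\theta)A+\phi\,\partial_\theta .$$
Then $X$ is transverse to $\Sigma$, and $R_*X=-X$.

Let $\Sigma_0$ be the open set of points of $\Sigma$ whose forward orbit returns to $\Sigma$, and let $H$ be the first return map. If $p\in\Sigma_0$ has first return time $T$, then
$$X^{-T}p=RX^Tp=X^Tp .$$
So $p$ has period $2T$, and $H$ is an involution of $\Sigma_0$. If $Hp=p$, then $X^{T/2}p$ is fixed by $R$ and lies in $\Sigma$, contrary to the choice of $T$. Thus $H$ has no fixed point, and $\Sigma_0/H$ is a manifold. Let $U$ be the union of the orbits through $\Sigma_0$. It is open, and the natural map $U\to\Sigma_0/H$ is a submersion which is constant on orbits.

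If $\Sigma_0=\Sigma$, the return time would be bounded. Then $U$ would be compact and open, so $U=M$. This is impossible, because $\Lambda\times\{0\}$ is invariant and misses $\Sigma$. As $\Sigma$ is connected, it follows that $\Sigma_0/H$ has no compact component. Every manifold without compact components carries a smooth real function without critical points \cite{Hi1}. Pulling one back, we obtain $F:U\to\R$ with $XF=0$ and $dF\ne0$ everywhere.

By Lemma \ref{flat}, there is a smooth vector field $Z$ on $M$ which equals $X$ outside $U$ and equals $X+\rho\nabla F$, with $\rho>0$, on $U$. Both $M\setminus U$ and $U$ are $Z$-invariant. On $U$ we have $ZF>0$, so $U$ contains no recurrent point of $Z$.

Now let $p\notin U$ be recurrent. Its orbit is an $X$-orbit which meets $\Sigma$ at most once. So from some time on $\theta\in(-1,1)$ is non-decreasing along it, and hence constant by Lemma \ref{mono}. This forces $\phi=0$, so $p\in\Lambda\times\{0\}$. There $Z=A$. By Lemma \ref{geod}, the flow of $Z$ has a unique invariant measure $\mu$, and its entropy is positive.

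For all but countably many $t>0$, the map $Z^t$ is ergodic for $\mu$. Fix such a $t$, and let $\nu$ be $Z^t$-invariant. Then $\frac1t\int_0^tZ^r_*\nu\,dr=\mu$. By extremality $Z^r_*\nu=\mu$ for almost every $r$, so $\nu=\mu$. This settles $n=4$. For $n>4$, multiply by a minimal translation of $\T^{n-4}$ which has no eigenvalue other than $1$ in common with $(Z^t,\mu)$. The two systems are disjoint, so the product is uniquely ergodic.
\end{proof}

\part{Applications of the Realization Theorem} \label{p3}

In this part $M=S^{13}\times\T$. Note that Theorem \ref{main} and Poincar\'e's recurrence theorem give \eqref{meas}. Thus $j_*$ is an affine homeomorphism from $\mathcal P(Y,\sigma)$ onto $\mathcal P(M,f)$, and corresponding measures define isomorphic systems.

\section{Invariant measures and entropy functions} \label{s-meas}

In this section we combine \eqref{meas} with two known realization theorems for subshifts.

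\begin{thm} \label{jk}
An ergodic automorphism of a Lebesgue space is isomorphic to a uniquely ergodic smooth diffeomorphism of a closed manifold if and only if its entropy is finite. The manifold can always be taken to be $M$.
\end{thm}
\begin{proof}
A diffeomorphism of a closed manifold is Lipschitz, so it has finite entropy. Conversely, Krieger \cite{Kr} proved that a non-atomic ergodic automorphism of finite entropy is isomorphic to a minimal uniquely ergodic subshift. In the atomic case a periodic orbit is such a model. Now apply \eqref{meas}.
\end{proof}

\begin{thm} \label{entfun}
Let $\mathcal K$ be a non-empty metrizable Choquet simplex, and let $h:\mathcal K\to[0,\infty)$. The following are equivalent.
\begin{enumerate}
\item There are a smooth diffeomorphism $f$ of a closed manifold and an affine homeomorphism from $\mathcal K$ onto its set of invariant measures which carries $h$ to $\mu\mapsto h_\mu(f)$.
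\item $h$ is affine and upper semi-continuous.
\end{enumerate}
\end{thm}
\begin{proof}
Entropy is always affine. It is upper semi-continuous for $C^\infty$ diffeomorphisms by Newhouse's theorem \cite{Ne}. So (1) implies (2). Downarowicz and Serafin \cite{DS} proved that every pair $(\mathcal K,h)$ as in (2) is realized in this sense by a subshift. So (2) implies (1), by \eqref{meas}.
\end{proof}

\begin{cor}
Every non-empty compact set $E\subseteq[0,\infty)$ is the set of entropies of the ergodic measures of a smooth diffeomorphism of $M$.
\end{cor}
\begin{proof}
Let $\mathcal K$ be the simplex of probability measures on $E$, and let $h(\nu)=\int t\,d\nu(t)$.
\end{proof}

\section{Local entropy and entropy tuples} \label{s-local}

In this last section we return to local entropy theory. Denote by $E_n(X,T)$ the set of entropy $n$-tuples of a system, and by $\Delta_n$ the diagonal of $X^n$. For $\mu\in\mathcal P(X,T)$, let $\lambda_n(\mu)$ be the $n$-fold relatively independent self-joining of $\mu$ over its Pinsker algebra. We use the variational relation (\cite{Gl, HY}, see also \cite[\S 13]{DZ})
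\begin{equation} \label{tuples}
E_n(X,T)=\bigcup_{\mu\in\mathcal P(X,T)}\operatorname{supp}\lambda_n(\mu)\setminus\Delta_n,\qquad n\ge2 .
\end{equation}

\begin{thm} \label{local}
Let $Y$, $f$ and $j$ be as in Theorem \ref{main}. For every finite open cover $\mathcal U$ of $M$, every continuous $\varphi:M\to\R$ and every $n\ge2$,
$$P(f,\varphi,\mathcal U)=P(\sigma,\varphi\circ j,j^{-1}\mathcal U),\qquad E_n(M,f)=(j\times\dots\times j)\,E_n(Y,\sigma).$$
\end{thm}
\begin{proof}
Let $\nu\in\mathcal P(Y,\sigma)$. A Borel partition of $j(Y)$ which refines a finite cover of $M$ extends to a Borel partition of $M$ which refines that cover. Hence $h_{j_*\nu}(f,\mathcal U)=h_\nu(\sigma,j^{-1}\mathcal U)$. The first identity now follows from \eqref{lvp} and \eqref{meas}. The second follows from \eqref{tuples} and \eqref{meas}, since $\lambda_n(j_*\nu)$ is the image of $\lambda_n(\nu)$.
\end{proof}

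The next corollary shows that the weak horseshoes of local entropy theory cannot be improved to true ones by assuming smoothness, for deterministic or for random systems.

\begin{cor}
For every $h\in(0,\infty)$ there is a smooth diffeomorphism $f$ of $M$ with the following properties.
\begin{enumerate}
\item It has a unique invariant measure $\mu$, which is Bernoulli of entropy $h$.
\item It has no periodic point, and $\Lambda=\operatorname{supp}\mu$ is its only minimal set.
\item $E_n(M,f)=\Lambda^n\setminus\Delta_n$ for every $n\ge2$.
\item Over any ergodic automorphism $(\Omega,\mathbb P,\vartheta)$ of zero entropy, the smooth random dynamical system with fiber maps $f$ has exactly one invariant measure with marginal $\mathbb P$. The fiber entropy of this measure is $h$.
\end{enumerate}
\end{cor}
\begin{proof}
Apply Theorem \ref{main} to a minimal uniquely ergodic subshift which models a Bernoulli shift of entropy $h$. This gives (1). It also gives (2), because minimal sets consist of recurrent points. The Pinsker algebra of $\mu$ is trivial, so $\lambda_n(\mu)=\mu^n$, and (3) follows from \eqref{tuples}. A measure as in (4) is a joining of $\mathbb P$ with $\mu$. Bernoulli shifts are disjoint from systems of zero entropy, so it equals $\mathbb P\times\mu$.
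\end{proof}

We finish with the questions which our constructions leave open.

\begin{ques}
Can a smooth diffeomorphism of positive entropy be both minimal and uniquely ergodic? Is there a smooth uniquely ergodic diffeomorphism of positive entropy in dimension three?
\end{ques}

\begin{ques}
Does Theorem \ref{main} have a random version? That is, does every random subshift on a finite alphabet, in the sense of \cite[\S 4]{DZ}, embed in a smooth random dynamical system over the same base so as to carry all of its invariant measures?
\end{ques}

\end{document}
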